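# A $p$-adic Jacquet–Langlands functor from $p$-adic period domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scholze's $p$-adic Jacquet–Langlands functor is built from a period domain which happens to be proper, and this has confined it to the Lubin–Tate case. We attach a functor on mod $p^m$ representations to every basic local Shimura datum, and we prove a local-global compatibility theorem for it. If the non-basic Newton strata of the flag variety have codimension at least two, the functor takes the $p$-adic automorphic forms on the definite group uniformizing the basic locus of a compact Shimura variety of Hodge type to the completed cohomology of the whole variety, in every degree. The condition holds whenever the source group is quasi-split. The main ingredient is a Hartogs theorem for the Hodge–Tate period map.

## 1. Introduction

Fix a prime $p$ and an integer $m\ge 1$. We put $\Lambda=\mathbb Z/p^m$ and $C=\mathbb C_p$. The letter $K$ stands for a finite extension of $\mathbb Q_p$.

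### 1.1. History and motivation

One studies the $p$-adic cohomology of Drinfeld's symmetric spaces and their coverings, as in [CDN] and [Bos], in the hope of finding in it the $p$-adic Langlands correspondence beyond $\mathrm{GL}_2(\mathbb Q_p)$. For $\mathrm{GL}_n(K)$, Scholze [Sch18] found a way of doing this by using coefficients. A smooth $p$-torsion representation $\pi$ of $\mathrm{GL}_n(K)$ descends along the Gross–Hopkins map to a sheaf $\mathcal F_\pi$ on $\mathbb P^{n-1}$. The cohomology of this sheaf carries actions of the Galois group of $K$ and of the units of the division algebra of invariant $1/n$. When $\pi$ is a space of $p$-adic automorphic forms on a definite group, one obtains the completed cohomology of a Shimura variety.

This functor has been studied intensively, see for instance [Liu], [LQ], [HM], [DRC], [Xiao]. To our knowledge, its local-global compatibility has not been extended to other period domains. The obstacle is that they are almost never proper (see Rapoport's appendix to [Sch18]). They then uniformize only an open part of a Shimura variety, the basic locus. With $\ell$-adic coefficients, the remaining Newton strata contribute essentially to the cohomology.

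We show that for completed cohomology at $\ell=p$ the basic locus usually suffices.

### 1.2. Main results

Let $G$ be a connected reductive group over $\mathbb Q_p$ and $\mu$ a minuscule cocharacter with reflex field $E$. Let $\mathcal F\ell$ be the associated flag variety over $C$, of dimension $d$, and let
$$j:\Omega\hookrightarrow\mathcal F\ell$$
be the basic Newton stratum. This is a $p$-adic period domain. Drinfeld's space and Scholze's $\mathbb P^{n-1}$ are both examples. The local Shimura variety of infinite level is a torsor over $\Omega$ under $J(\mathbb Q_p)$, for an inner form $J$ of $G$. Hence every smooth $\Lambda$-representation $\pi$ of $J(\mathbb Q_p)$ defines an étale sheaf $\mathcal F_\pi$ on $\Omega$.

Let $c$ be the codimension of $\mathcal F\ell\setminus\Omega$. We have $c\ge2$ if $J$ is quasi-split, and $c\ge r$ if $J(\mathbb Q_p)=\mathrm{GL}_r(D)$ for a division algebra $D$ (Lemma 2.2).

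In Definition 2.4 we construct purely local functors
$$\mathcal S^i:\{\text{smooth representations of }J(\mathbb Q_p)\}\longrightarrow\{\text{representations of }G(\mathbb Q_p)\times W_E\}.$$
For $m=1$, we regard $\mathcal F_\pi\otimes\mathcal O^+/p$ as a sheaf on the topological space $|\Omega|$, extend it to $|\mathcal F\ell|$ by the *underived* direct image $j_*$, and take Frobenius invariants in its cohomology.

Now consider a compact Shimura variety of Hodge type with local datum $(G,\mu)$ at $p$, and fix a small tame level. We assume the uniformization of its basic locus. This is a theorem of Rapoport–Zink in the PEL case and of Kim in the unramified Hodge type case with $p$ odd; see §5.1 for the statement. Let $\widetilde H^i$ be the completed cohomology with coefficients in $\Lambda$. Let $\pi$ be the $J(\mathbb Q_p)$-representation on the $\Lambda$-valued automorphic forms of the definite inner form that appears in the uniformization.

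**Theorem 1.1** (Theorem 5.3). *If $c\ge 2$, then for all $i\ge0$ there is a natural isomorphism*
$$\widetilde H^i\cong\mathcal S^i(\pi),$$
*equivariant for $G(\mathbb Q_p)\times W_E$ and for the Hecke operators away from $p$.*

So the abstract $J(\mathbb Q_p)$-representation $\pi$ determines the completed cohomology together with its local Galois action. In high degrees one can also use plain étale cohomology, as Scholze does.

**Theorem 1.2** (Theorem 5.4). *The natural map $H^i_c(\Omega,\mathcal F_\pi)\to\widetilde H^i$ is bijective for $i\ge d-c+3$ and surjective for $i=d-c+2$. In particular, if $c\geq 3$, then*
$$H^d_c(\Omega,\mathcal F_\pi)\cong\widetilde H^d .$$

Taking for $\Omega$ the period domains in Grassmannians, we obtain a $p$-adic Jacquet–Langlands transfer from $\mathrm{GL}_n(K)$ to each of its non-split inner forms, compatible with completed cohomology. The theorems also apply to groups that are not inner forms of $\mathrm{GL}_n$, such as $p$-adic unitary groups. See §6.

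**Remark 1.3.** If $\Omega=\mathcal F\ell$, then $c=\infty$, and Theorem 1.2 is the local-global compatibility of [Sch18] and [Liu]. Among earlier works with non-proper $\Omega$, the closest are [Cho], which compares the mod $p$ cohomology of the modular curve with that of its supersingular locus (there $c=1$), and [CDHN], which treats weakly admissible period domains with constant coefficients.

**Remark 1.4.** Our results have three limitations.

1. Scholze proves that his functor preserves admissibility. We obtain the admissibility of $\mathcal S^i(\pi)$ only for $\pi$ of global origin, through Theorem 1.1. We do not know whether it holds for every admissible $\pi$.
2. The results pass to localizations at maximal ideals of the Hecke algebra. We do not prove them for Hecke eigenspaces.
3. If $c=1$, as happens when $\Omega$ is Drinfeld's space, we obtain only a surjection onto $\widetilde H^d$ after extending coefficients (Theorem 5.4(ii)). The comparison map of Theorem 1.1 can then fail to be bijective (Remark 5.5).

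### 1.3. Overview of the strategy

Take $m=1$. Let $X$ be the perfectoid Shimura variety and $\pi_{\mathrm{HT}}:X\to\mathcal F\ell$ its Hodge–Tate period map. By [Sch15], the sheaf $\mathcal P=\pi_{\mathrm{HT}*}(\mathcal O^+/p)$ on $|\mathcal F\ell|$ almost computes $\widetilde H^*\otimes\mathcal O_C/p$. Uniformization expresses $\mathcal P|_\Omega$ in terms of $\pi$. It remains to recover $\mathcal P$ from this restriction.

**Theorem 1.5** (cf. Theorem 4.2). *The local cohomology sheaves of $\mathcal P$ along $\mathcal F\ell\setminus\Omega$ are almost zero in degrees less than $c$. In particular, if $c\ge2$, then $\mathcal P\to j_*j^*\mathcal P$ is an almost isomorphism.*

At finite level the non-basic locus has non-empty interior, so this is not the removal of a small analytic subset of the Shimura variety. We work instead on formal models of the flag variety, where the non-basic locus does specialize to a subset of codimension at least $c$. The period map is integral on special fibres, so this bound persists on affine models of the Shimura variety at finite level. There, Zavyalov's local duality gives the required depth for the nearby cycles of $\mathcal O^+/p$.

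Three ideas are borrowed. The integrality is an observation from the proof of [CS, Proposition 6.1.3]. The link between perversity and almost Cohen–Macaulay properties is central to [Bha]. Bounding cohomology by Krull dimension, which gives Theorem 1.2, follows [Sch15, §IV.2].

### 1.4. Leitfaden of the paper

The local functors are defined in §2. In §3 we bound the depth of $p$-adic nearby cycles, and in §4 we deduce a Hartogs theorem for perfectoid towers. Shimura varieties enter in §5, where Theorems 1.1 and 1.2 are proved. Consequences and examples are collected in §6.

### 1.5. Notation and conventions

Let $k$ be the residue field of $C$, viewed as a subring of $\mathcal O_C/p$. We put
$$A=W(\mathcal O_C^\flat),\qquad u=[p^\flat],\qquad \mathfrak a=\bigcup_n u^{1/p^n}A.$$
The ideal $\mathfrak a$ is flat and idempotent, and the Frobenius $\varphi$ maps it bijectively to itself. An $A$-module is *almost zero* if it is killed by $\mathfrak a$. For modules over $A/(p,u)=\mathcal O_C/p$ this is the usual notion. We write $\approx$ for almost isomorphisms.

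For a rigid space or a locally spatial diamond $Y$ over $C$, let $\lambda:Y_{\text{ét}}\to|Y|$ be the natural map of sites. Our coefficient sheaf is
$$\mathbb A=W(\mathcal O^{\flat+})/(p^m,u).$$
It is flat over $\Lambda$, it has a Frobenius $\varphi$, and it is an iterated extension of $m$ copies of $\mathcal O^+/p$. We use the following standard facts, which reduce to the case $m=1$.

* **(A1)** $\mathbb A$ is an étale sheaf, and its formation commutes with pro-étale pullback. The cohomology of $\mathbb A$, and that of $\Lambda$, commutes with limits of finite étale towers of qcqs spaces ([MW, Proposition 2.13], [Sch17, Proposition 14.9]).
* **(A2)** If $Y=\mathrm{Spa}(R,R^+)$ is affinoid perfectoid, then $H^0(Y,\mathcal O^+/p)\approx R^+/p$, and $H^i(Y,\mathbb A)\approx0$ for $i>0$ ([Sch13, Lemma 4.10]). Moreover $H^i(Y,\Lambda)=0$ for $i>1$, by tilting and Artin–Schreier theory.
* **(A3)** If $Y$ is a smooth proper rigid space, then $H^i(Y,\Lambda)\otimes_{\mathbb Z_p}A/u\to H^i(Y,\mathbb A)$ is an almost isomorphism ([Sch13, Theorem 5.1]).

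For elements $h_1,\dots,h_r$ of a ring and a complex of modules $M$, we write $R\Gamma_{(h)}(M)$ for its local cohomology. It is computed by the Čech complex $M\to\prod_i M[1/h_i]\to\cdots$.

## 2. Period domains and the local functor

This section is purely local. We estimate $c$ and define the functors $\mathcal S^i$.

### 2.1. Newton strata

Our sign conventions are those of [CS]. A point of $\mathcal F\ell=\mathcal F\ell_{G,\mu}$ defines a modification of the trivial $G$-bundle on the Fargues–Fontaine curve. The isomorphism class of this modification gives a stratification
$$|\mathcal F\ell|=\bigsqcup_{b'\in B(G,\mu^{-1})}\mathcal F\ell^{b'}.$$
Each stratum is stable under specialization and generization. The stratum $\Omega$ of the basic class $b$ is open [CS, §3.5]. The Krull dimension of $\mathcal F\ell^{b'}$ is $d-\langle2\rho,\nu_{b'}\rangle$, where $\nu_{b'}$ is the dominant Newton point ([CS, Proposition 4.2.23], and in general [CFS, Proposition 5.3] or [Shen, Proposition 3.1]).

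**Definition 2.1.** We put $Z=|\mathcal F\ell|\setminus|\Omega|$ and
$$c=\min\{\langle2\rho,\nu_{b'}\rangle: b'\in B(G,\mu^{-1}),\ b'\ne b\},$$
with $c=\infty$ if $Z$ is empty.

Thus $c\ge 1$, and $Z$ is a closed subset of Krull dimension $d-c$ which is stable under generization. Let $J=J_b$.

**Lemma 2.2.**

(i) *If $J$ is quasi-split, then $c\ge2$.*

(ii) *If $J^{\mathrm{ad}}=\mathrm{Res}_{K/\mathbb Q_p}\mathrm{PGL}_r(D)$, with $D$ a central division algebra over $K$, then $c\ge r$.*

*Proof.* We use Kottwitz's description of $B(G)$ [Kot].

(i) Twisting by $b$ identifies $B(G)$ with $B(J)$ and changes Newton points by a central cocharacter. We must therefore show that $\langle2\rho,\nu\rangle\ge2$ for the Newton point $\nu$ of a non-basic class of $B(J)$ with trivial Kottwitz invariant.

Fix a Borel pair of $J$, take $\nu$ dominant, and let $L$ be its centralizer. The class comes from a basic class of $L$. Its Kottwitz invariant for $L$ becomes trivial for $J$, so it is represented by an element $x$ of the coroot lattice of $J$. Modulo the $\mathbb Q$-span of the coroots of $L$, the point $\nu$ equals the Galois average of $x$. Hence $\nu$ is a rational combination of simple coroots, with non-negative coefficients because it is dominant.

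For a Galois orbit $O$ of simple coroots not belonging to $L$, let $n_O$ be the sum of the coefficients of $\nu$ over $O$. This equals the corresponding sum for $x$, so it is an integer. The $n_O$ do not all vanish, since $\nu\neq0$ is orthogonal to the roots of $L$. The character $2\rho-2\rho_L$ kills the coroots of $L$ and is at least $2$ on every other simple coroot. Therefore
$$\langle2\rho,\nu\rangle=\langle2\rho-2\rho_L,\nu\rangle\ge2\sum_On_O\ge2 .$$

(ii) The number $c$ depends only on the adjoint datum. Let $n^2=\dim_K M_r(D)$. After twisting to $\mathrm{GL}_n$ over $K$, the Newton points become concave lattice polygons from $(0,0)$ to a fixed point $(n,e)$ with $\gcd(n,e)=r$. The number $\langle2\rho,\nu\rangle$ is twice the area between the polygon and the chord. The chord contains $r+1$ lattice points, and a non-basic polygon has a lattice vertex off the chord. So the area is at least $r/2$. ∎

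### 2.2. Frobenius invariants

We need a form of Frobenius invariants which does not see almost zero modules. For an $A$-module $Y$ with a $\varphi$-semilinear endomorphism $\varphi$, put
$$Y^{(\varphi)}=\{h\in\mathrm{Hom}_A(\mathfrak a,Y):\ \varphi\circ h\circ\varphi^{-1}=h\}.$$
The functor $\mathrm{Hom}_A(\mathfrak a,-)$ turns almost isomorphisms into isomorphisms [GR, §2.2]. Hence $(-)^{(\varphi)}$ turns $\varphi$-equivariant almost isomorphisms into isomorphisms.

**Lemma 2.3.** *For every $\Lambda$-module $N$, the map $N\to(N\otimes_{\mathbb Z_p}A/u)^{(\varphi)}$ sending $x$ to $a\mapsto x\otimes a$ is bijective.*

*Proof.* For $s\in\mathbb Z[1/p]_{>0}$, put $Y_s=N\otimes A/u^s$. The rings $A/u^s$ are flat over $\mathbb Z_p$, so $u$ acts injectively on $N\otimes A$. We claim that $Y_1$ has no non-zero element killed by $\mathfrak a$, and that $Y_s^{\varphi=1}=N$. By flatness, both claims reduce to finite $N$ and then, by dévissage, to $N=\mathbb F_p$. They are clear for the local ring $\mathcal O_C^\flat/(p^\flat)^s$.

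Let $h\in Y_1^{(\varphi)}$. For $a\in\mathfrak a$ we have $ah(u)=uh(a)=0$, so $h(u)=0$. Let $\varepsilon=p^{-n}$ with $n\ge1$. Then $h(u^\varepsilon)$ is killed by $u^{1-\varepsilon}$, so it equals $u^\varepsilon x_n$ for a unique $x_n\in Y_{1-\varepsilon}$.

By linearity, $x_{n+1}$ maps to $x_n$. The identity $h(u^\varepsilon)=\varphi(h(u^{\varepsilon/p}))$ then gives $\varphi(x_n)=x_n$. So all the $x_n$ are one and the same element $x\in N$, and this is the unique preimage of $h$. ∎

### 2.3. The functor

Let $\mathcal M\to\Omega$ be the pro-étale $J(\mathbb Q_p)$-torsor of isomorphisms between the modified bundle and $\mathcal E_b$. It is the local Shimura variety of infinite level over $C$ [SW, Lectures 23–24]. It is equivariant for $G(\mathbb Q_p)\times W_E$, where $W_E$ acts through the Weil descent datum.

Let $\pi$ be a smooth $\Lambda$-representation of $J(\mathbb Q_p)$. As in [Sch18, §3], we let $\mathcal F_\pi$ be the étale sheaf on $\Omega$ whose sections over $U$ are the $J(\mathbb Q_p)$-equivariant locally constant maps $|U\times_\Omega\mathcal M|\to\pi$.

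**Definition 2.4.** We put $\mathcal P_\pi=\lambda_*(\mathcal F_\pi\otimes_\Lambda\mathbb A)$, a sheaf on $|\Omega|$, and
$$\mathcal S^i(\pi)=H^i(|\mathcal F\ell|,j_*\mathcal P_\pi)^{(\varphi)}.$$
Neither $\lambda_*$ nor $j_*$ is derived.

The group $G(\mathbb Q_p)\times W_E$ acts on $\mathcal S^i(\pi)$ by transport of structure. The functors $\mathcal S^i$ are additive and depend only on $(G,\mu)$. They do not change if we enlarge $m$ while keeping $\pi$ fixed.

## 3. The depth of $p$-adic nearby cycles

Here we prove the finite level statement behind Theorem 1.5. We rely on the following results.

**Theorem 3.1** (Zavyalov). *Let $\mathfrak W$ be a separated admissible formal $\mathcal O_C$-scheme with reduced special fibre, whose generic fibre is smooth of pure dimension $d$. Let $\mathfrak W_0$ be its reduction modulo $p$, with dualizing complex $\omega^\bullet$ relative to $\mathcal O_C/p$. Let $\Psi$ be the derived direct image of $\mathcal O^+/p$ from the étale site of the generic fibre to $\mathfrak W_0$.*

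(i) *The cohomology sheaves of $\Psi$ are almost coherent, and almost zero outside degrees $[0,d]$.*

(ii) *Up to a Tate twist, $\Psi\approx R\mathcal Hom(\Psi,\omega^\bullet)[-2d]$.*

Part (i) is [Zav1, Theorem 6.13.5]. Part (ii) is the local duality theorem of [Zav2]; see §1.2 there, steps (5) and (6).

**Proposition 3.2.** *Let $W=\mathrm{Spa}(B,B^\circ)$ be a smooth affinoid over $C$ of pure dimension $d$, and let $e\ge0$. Let $h_1,\dots,h_r\in B^\circ/p$ be elements whose zero locus $T\subset\mathrm{Spec}(B^\circ/p)$ has dimension at most $d-e$. Then $R\Gamma_{(h)}R\Gamma(W,\mathcal O^+/p)$ is almost concentrated in degrees $\ge e$.*

*Proof.* We may assume that $T\neq\emptyset$, since otherwise the complex is zero. As $C$ is algebraically closed and $B$ is reduced, $\mathrm{Spf}\,B^\circ$ is admissible with reduced special fibre [BGR, §6.4]. Put $M=R\Gamma(W,\mathcal O^+/p)$. Taking global sections in Theorem 3.1, we find that $M$ is almost concentrated in degrees $\le d$, and that
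$$M\approx R\mathrm{Hom}_{B^\circ/p}(M,\omega^\bullet)[-2d].$$

Choose a Noether normalization of the special fibre, and lift it to a map
$$P=(\mathcal O_C/p)[x_1,\dots,x_d]\to B^\circ/p.$$
This map is finite, because the maximal ideal of $\mathcal O_C/p$ consists of nilpotent elements. Thus $\omega^\bullet=R\mathrm{Hom}_P(B^\circ/p,P)[d]$, and
$$M\approx R\mathrm{Hom}_P(M,P)[-d].\tag{3.1}$$

The image of $T$ in $|\mathrm{Spec}\,P|=|\mathrm{Spec}\,k[x_1,\dots,x_d]|$ is closed of codimension at least $e$. So there is a regular sequence $g_1,\dots,g_e$ in $k[x_1,\dots,x_d]$ vanishing on it. By flatness, $g^n=(g_1^n,\dots,g_e^n)$ is a regular sequence in $P$ for every $n\geq 1$. Applying the cohomological Koszul complex to (3.1) gives
$$\mathrm{Kos}(g^n;M)\approx R\mathrm{Hom}_P\big(M,P/(g^n)\big)[-d-e].$$
Since $M$ lies almost in degrees $\le d$, the complex $R\mathrm{Hom}_P(M,P/(g^n))$ lies almost in degrees $\ge-d$. The right-hand side therefore lies almost in degrees $\ge e$.

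Taking the colimit over $n$, the same holds for $R\Gamma_{(g)}(M)$. The $g_i$ vanish on $T$, so $R\Gamma_{(h)}(M)=R\Gamma_{(h)}R\Gamma_{(g)}(M)$. We conclude by the left exactness of $R\Gamma_{(h)}$. ∎

## 4. A Hartogs theorem for perfectoid towers

We now pass to infinite level, in a setting that retains only what is needed from Shimura varieties.

### 4.1. Statement

Let $(X_n)_{n\geq 0}$ be a tower of smooth proper rigid spaces over $C$ of pure dimension $d$, with finite étale surjective transition maps. Let $X=\varprojlim X_n$, as a diamond. Let $f:X\to Y$ be a map to a smooth proper rigid space over $C$.

**Definition 4.1.** An affinoid open $V\subset Y$ is *good* if the following two conditions hold.

* For all large $n$, the open $f^{-1}(V)$ is the preimage of an affinoid open $W_n=\mathrm{Spa}(B_n,B_n^\circ)$ of $X_n$.
* The space $f^{-1}(V)=\mathrm{Spa}(R,R^+)$ is affinoid perfectoid, with $R^+$ the $p$-adic completion of $\varinjlim B_n^\circ$.

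Rational subsets of good affinoids are good [Sch13, Lemma 4.5]. We assume throughout this section that $Y$ is covered by good affinoids, so that they form a basis of $|Y|$. Put $\mathcal P=\lambda_*f_*\mathbb A$. By (A2),
$$\mathcal P\approx R\lambda_*Rf_*\mathbb A.\tag{4.1}$$

**Theorem 4.2.** *Let $Z\subset|Y|$ be closed, stable under generization, and of Krull dimension at most $d-e$. Then the local cohomology sheaves $\mathcal H^i_Z(\mathcal P)$ are almost zero for $i<e$.*

### 4.2. Two bounds on dimensions

**Lemma 4.3.** *Let $Z$ be as in Theorem 4.2. Let $V\subset Y$ be a quasi-compact open with an admissible formal model $\mathfrak V$. Then the closure $Z_{\mathfrak V}$ of the specialization $\mathrm{sp}(Z\cap V)$ in $|\mathfrak V|$ has dimension at most $d-e$.*

*Proof.* Let $\eta$ be the generic point of an irreducible component of $Z_{\mathfrak V}$, of dimension $a$. The set $\mathrm{sp}(Z\cap V)$ is pro-constructible, so its closure consists of its specializations. Hence $\eta=\mathrm{sp}(z)$ for some $z\in Z$.

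Let $z_0$ be the rank one generization of $z$, and let $\kappa$ be the residue field of its valuation ring. The point $z$ corresponds to a valuation ring of $\kappa$ over $k$ whose residue field contains $k(\eta)$. So $\kappa$ has transcendence degree at least $a$ over $k$, and it has a valuation of rank at least $a$ which is trivial on $k$.

As $Y$ is proper, this valuation and its coarsenings define a chain of specializations of $z_0$ in $Y$, of length at least $a$. The chain lies in $Z$, because $Z$ is closed and contains $z_0$. Therefore $a\le d-e$. ∎

**Lemma 4.4** (cf. the proof of [CS, Proposition 6.1.3]). *Let $V$ be good, with an affine admissible formal model $\mathrm{Spf}\,D$. Then $R^+/p$ is integral over $D/p$.*

*Consequently, let $h_1,\dots,h_r\in D$, and take $n$ so large that their images in $R^+/p$ come from $B_n^\circ/p$. Then the dimension of their zero locus in $\mathrm{Spec}(B_n^\circ/p)$ is at most that of their zero locus in $\mathrm{Spec}(D/p)$.*

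*Proof.* Let $R'\subset R^+$ be the integral closure in $R$ of the subring generated by the image of $D$ and by $R^{\circ\circ}$. It is a ring of integral elements. We show that $R'=R^+$. It suffices to show that every map $(R,R')\to(L,L^+)$ to a perfectoid field with a valuation subring sends $R^+$ into $L^+$.

Such a map gives $\mathrm{Spa}(L,\mathcal O_L)\to f^{-1}(V)\subset X$. By the valuative criterion for each proper space $X_n$, this extends uniquely to $x:\mathrm{Spa}(L,L^+)\to X$. On the other hand, $D\to L^+$ defines a map $y:\mathrm{Spa}(L,L^+)\to V\subset Y$. The maps $f\circ x$ and $y$ agree on $\mathrm{Spa}(L,\mathcal O_L)$, so they agree because $Y$ is separated. Thus $x$ factors through $f^{-1}(V)=\mathrm{Spa}(R,R^+)$, as required.

Elements of $R^{\circ\circ}$ are nilpotent modulo $p$, so the first assertion follows.

The maps $B_n^\circ\to B_{n'}^\circ$ are injective and integral. Hence $\mathrm{Spec}(R^+/p)\to\mathrm{Spec}(B_n^\circ/p)$ is integral and surjective, and the zero loci of $h$ in these two spectra have the same dimension. The one in $\mathrm{Spec}(R^+/p)$ is integral over the zero locus in $\mathrm{Spec}(D/p)$. This gives the second assertion. ∎

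### 4.3. Proof of Theorem 4.2

By (4.1) and dévissage we may take $m=1$. It is enough to show that $R\Gamma_{Z\cap V}(|V|,\mathcal P)$ lies almost in degrees $\ge e$ for every good $V$.

*Step 1: reduction to a formal model.* Let $\mathfrak V$ run through the admissible blow-ups of $\mathrm{Spf}\,\mathcal O^+(V)$, and put $U_{\mathfrak V}=\mathrm{sp}^{-1}(\mathfrak V\setminus Z_{\mathfrak V})$. These sets form a filtered family of opens of $V\setminus Z$.

They cover $V\setminus Z$. Indeed, a quasi-compact open of $V\setminus Z$ is of the form $\mathrm{sp}^{-1}(\mathfrak U)$ for an open $\mathfrak U$ of some $\mathfrak V$. This $\mathfrak U$ is disjoint from $\mathrm{sp}(Z\cap V)$, hence from its closure. It follows that
$$R\Gamma_{Z\cap V}(|V|,\mathcal P)=R\varprojlim_{\mathfrak V}\ \mathrm{fib}\big(R\Gamma(|V|,\mathcal P)\to R\Gamma(|U_{\mathfrak V}|,\mathcal P)\big).$$
All these complexes lie in degrees $\geq 0$, and the derived limits of a system killed by $\mathfrak a$ are killed by $\mathfrak a$. So it suffices to treat the fibre for one $\mathfrak V$.

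*Step 2: reduction to an affine model.* Cover $\mathfrak V$ by the finitely many standard charts of the blow-up. Their finite intersections are affine, and the generic fibres of these intersections are rational subsets of $V$, hence good. By the Čech spectral sequence, we may replace $\mathfrak V$ by one such intersection $\mathrm{Spf}\,D$. We replace $V$ by its generic fibre and $Z_{\mathfrak V}$ by its trace on $\mathrm{Spf}\,D$.

Choose $h_1,\dots,h_r\in D$ cutting out this trace. By Lemma 4.3, their zero locus in $\mathrm{Spec}(D/p)$ has dimension at most $d-e$.

The open $U_{\mathfrak V}$ is now the union of the good affinoids $\{|h_i|=1\}$. If $h$ is a product of some of the $h_i$, then (A2) and (4.1) give
$$R\Gamma(\{|h|=1\},\mathcal P)\approx(R^+/p)[1/h].$$
So the fibre in Step 1 is almost isomorphic to $R\Gamma_{(h)}(R^+/p)$.

*Step 3: descent to finite level.* By (A1) and (A2), we have $R^+/p\approx\varinjlim_nR\Gamma(W_n,\mathcal O^+/p)$. Local cohomology commutes with filtered colimits, so
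$$R\Gamma_{(h)}(R^+/p)\approx\varinjlim_n R\Gamma_{(h)}R\Gamma(W_n,\mathcal O^+/p).$$
By Lemma 4.4, the zero locus of $h$ in $\mathrm{Spec}(B_n^\circ/p)$ has dimension at most $d-e$. By Proposition 3.2, each term of the colimit lies almost in degrees $\ge e$. ∎

## 5. Local-global compatibility

We apply Theorem 4.2 to the Hodge–Tate period map, after identifying $\mathcal P$ over $\Omega$.

### 5.1. Shimura varieties

Fix a Shimura datum of Hodge type with group $\mathbf G$, whose Shimura varieties are proper. Fix an embedding of its reflex field into $C$, and let $(G,\mu)$ be the resulting local datum. Let $U^p\subset\mathbf G(\mathbf A_f^p)$ be a sufficiently small compact open subgroup.

For $U_p\subset G(\mathbb Q_p)$ compact open, let $X_{U_p}$ be the Shimura variety of level $U^pU_p$, as an adic space over $C$. It is smooth and proper of pure dimension $d$. Put
$$X=\varprojlim_{U_p} X_{U_p},\qquad \widetilde H^i=\varinjlim_{U_p} H^i(X_{U_p},\Lambda)=H^i(X,\Lambda).$$

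By [Sch15, Theorem IV.1.1] and [CS, §2], the space $X$ is perfectoid and there is a Hodge–Tate period map $f:X\to\mathcal F\ell$. This map is equivariant for $G(\mathbb Q_p)\times W_E$ and invariant under the Hecke correspondences away from $p$. Moreover, $\mathcal F\ell$ is covered by affinoids which are good for $f$.

**Assumption 5.1** (Uniformization of the basic locus). There is an isomorphism over $\Omega$
$$f^{-1}(\Omega)\cong(\mathcal M\times\Sigma)/J(\mathbb Q_p),$$
equivariant for $G(\mathbb Q_p)\times W_E$ and for the Hecke correspondences away from $p$. Here $\Sigma$ is a finite disjoint union of profinite sets $I(\mathbb Q)\backslash I(\mathbf A_f)/U^p$. Each $I$ is an inner form of $\mathbf G$ which is compact modulo centre over $\mathbb R$, with $I_{\mathbb Q_p}=J$ and $I(\mathbf A_f^p)=\mathbf G(\mathbf A_f^p)$. The group $G(\mathbb Q_p)\times W_E$ acts on $\mathcal M$, and the Hecke correspondences act on $\Sigma$.

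This is the infinite level form of the Rapoport–Zink uniformization theorem. It holds for the PEL data of [RZ, Chapter 6] with connected group, by [RZ, Theorems 6.30 and 6.36]. It also holds for Hodge type data with $p$ odd and $G$ unramified, by [Kim]. For the translation in terms of $f$ and $\mathcal M$, see [CS, §4] and [SW, Lecture 24]. For recent work on more general data, see [DvHKZ] and [ShWu].

From now on we put
$$\pi=C^\infty(\Sigma,\Lambda),$$
the admissible representation of $J(\mathbb Q_p)$ on the locally constant functions on $\Sigma$.

**Lemma 5.2.** *Over $\Omega$ there are natural isomorphisms $\mathcal F_\pi\cong Rf_*\Lambda$ and $\mathcal F_\pi\otimes_\Lambda\mathbb A\cong Rf_*\mathbb A$. In particular $j^*\mathcal P\cong\mathcal P_\pi$. These isomorphisms respect $\varphi$, the action of $G(\mathbb Q_p)\times W_E$, and the Hecke operators.*

*Proof.* A section of $\mathcal F_\pi$ over $U$ is the same thing as an invariant locally constant function on $|U\times_\Omega\mathcal M|\times\Sigma$. By Assumption 5.1, this is a locally constant function on $|U\times_{\mathcal F\ell}X|$. This defines both maps and gives their equivariance.

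We check étale locally that they are isomorphisms. Fix a compact open subgroup $J_0\subset J(\mathbb Q_p)$. The map $\mathcal M/J_0\to\Omega$ is étale and surjective. So we may work over a qcqs $U$ on which $\mathcal M$ is induced from a $J_0$-torsor $\widetilde U\to U$.

Write $\Sigma=\varprojlim\Sigma_i$ as a limit of finite $J_0$-sets. Then $U\times_{\mathcal F\ell}X$ is the limit of the finite étale covers
$$f_i:(\widetilde U\times\Sigma_i)/J_0\to U,$$
and $\mathcal F_\pi|_U=\varinjlim f_{i*}\Lambda$. As $f_i$ is finite étale, we have $Rf_{i*}\Lambda=f_{i*}\Lambda$ and $Rf_{i*}\mathbb A=f_{i*}\Lambda\otimes\mathbb A$. We pass to the limit using (A1).

A Hecke operator is a pullback followed by a trace, along finite étale maps over $\mathcal F\ell$. The trace is the sum over the fibres, both on $X$ and on $\Sigma$. This gives the compatibility with Hecke operators. ∎

### 5.2. The comparison theorems

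**Theorem 5.3.** *If $c\ge2$, then for all $i\ge0$ there is a natural isomorphism $\widetilde H^i\cong\mathcal S^i(\pi)$. It is equivariant for $G(\mathbb Q_p)\times W_E$ and for the Hecke operators away from $p$, and it is compatible with change of $m$.*

*Proof.* Consider the natural $\varphi$-equivariant maps
$$\widetilde H^i\otimes_{\mathbb Z_p}A/u\longrightarrow H^i(X,\mathbb A)\longleftarrow H^i(|\mathcal F\ell|,\mathcal P)\longrightarrow H^i(|\mathcal F\ell|,j_*\mathcal P_\pi).$$
The first is an almost isomorphism by (A3) and (A1). The second is an almost isomorphism by (4.1).

The third is induced by $\mathcal P\to j_*j^*\mathcal P=j_*\mathcal P_\pi$, where we use Lemma 5.2. This map of sheaves has kernel $\mathcal H^0_Z(\mathcal P)$ and cokernel $\mathcal H^1_Z(\mathcal P)$. By §2.1, the set $Z$ satisfies the hypotheses of Theorem 4.2 with $e=2$. So both sheaves are almost zero, and the third map is an almost isomorphism too.

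We now apply $(-)^{(\varphi)}$. By Lemma 2.3, the left end becomes $\widetilde H^i$. The right end becomes $\mathcal S^i(\pi)$ by definition. Every map used respects the stated actions and the change of $m$. ∎

Recall that $H^i_c(\Omega,\mathcal F)=H^i(\mathcal F\ell_{\text{ét}},j_!\mathcal F)$ for an étale sheaf $\mathcal F$ on $\Omega$.

**Theorem 5.4.** *With no assumption on $c$, the following statements hold, equivariantly for all the actions.*

(i) *The map $H^i_c(\Omega,\mathcal F_\pi)\to\widetilde H^i$ is bijective for $i\ge d-c+3$ and surjective for $i=d-c+2$.*

(ii) *The map $H^i_c(\Omega,\mathcal F_\pi\otimes\mathbb A)\to H^i(X,\mathbb A)\approx\widetilde H^i\otimes A/u$ is an almost isomorphism for $i\ge d-c+2$ and almost surjective for $i=d-c+1$. In particular, it is always almost surjective for $i=d$.*

*Proof.* We first note that $j_!R\lambda_*\mathcal F\to R\lambda_*j_!\mathcal F$ is an isomorphism for every étale sheaf $\mathcal F$ on $\Omega$. This is clear over $\Omega$. At a point $z\in Z$, the stalk of the target is the étale cohomology of $j_!\mathcal F$ on the localization of $\mathcal F\ell$ at $z$. The points of this localization are the generizations of $z$. They all lie in $Z$, so the stalk is zero.

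Let $\mathcal G$ be $\Lambda$ or $\mathbb A$, and put $\mathcal K=R\lambda_*Rf_*\mathcal G$. By Lemma 5.2 and the preceding paragraph, we have an exact triangle
$$R\Gamma_c(\Omega,\mathcal F_\pi\otimes\mathcal G)\to R\Gamma(X,\mathcal G)\to R\Gamma(Z,\mathcal K|_Z).$$
The cohomological dimension of a spectral space is at most its Krull dimension [Sche, Corollary 4.6]. For $Z$ this bound is $d-c$.

If $\mathcal G=\Lambda$, then $\mathcal K$ lies in degrees $0$ and $1$ by (A2), so the third term lies in degrees $\le d-c+1$. If $\mathcal G=\mathbb A$, then $\mathcal K$ lies almost in degree $0$, so the third term lies almost in degrees $\le d-c$. The long exact sequence gives (i) and (ii). ∎

**Remark 5.5.** Consider a compact Shimura curve with $G=\mathrm{GL}_2$. Then $\Omega$ is Drinfeld's half-plane and $c=1$. For small $U^p$, a connected component of the curve of level $\mathrm{GL}_2(\mathbb Z_p)$ contains several supersingular residue discs. The characteristic function of the preimage of one disc defines a $\mathrm{GL}_2(\mathbb Z_p)$-invariant element of $\mathcal S^0(\pi)$. It does not come from $\widetilde H^0$. Indeed, $\widetilde H^0\to\mathcal S^0(\pi)$ is injective by Theorem 4.2 with $e=1$, so a preimage would be invariant, hence constant on that component.

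## 6. An application

We spell out what the theorems say about the $p$-adic Jacquet–Langlands correspondence. Keep the setting of §5.1. Let $\mathbb T$ be the $\mathbb Z_p$-algebra of spherical Hecke operators at the primes different from $p$ at which $U^p$ is hyperspecial. Let $\mathfrak m\subset\mathbb T$ be a maximal ideal.

**Corollary 6.1.** *Assume $c\ge2$.*

(i) *We have $\widetilde H^i_{\mathfrak m}\cong\mathcal S^i(\pi_{\mathfrak m})$ for all $i$. If $c\ge3$, then also $\widetilde H^d_{\mathfrak m}\cong H^d_c(\Omega,\mathcal F_{\pi_{\mathfrak m}})$.*

(ii) *Consider a second global situation as in §5.1, with the same local datum $(G,\mu)$, and denote its objects by primes. Every isomorphism $\pi_{\mathfrak m}\cong\pi'_{\mathfrak m'}$ of $J(\mathbb Q_p)$-representations induces isomorphisms $\widetilde H^i_{\mathfrak m}\cong\widetilde H'^{\,i}_{\mathfrak m'}$ of $G(\mathbb Q_p)\times W_E$-representations, for all $i$.*

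*Proof.* Both $\pi$ and $\widetilde H^i$ are unions of finite $\mathbb T$-modules, so each is the direct sum of its localizations. Let $J_0\subset J(\mathbb Q_p)$ be an open pro-$p$ subgroup. Every non-zero $\pi_{\mathfrak m}$ meets the finite module $\pi^{J_0}$ non-trivially. Hence only finitely many $\pi_{\mathfrak m}$ are non-zero.

By Theorem 5.3 and additivity, $\widetilde H^i=\bigoplus_{\mathfrak m}\mathcal S^i(\pi_{\mathfrak m})$. The elements of $\mathbb T\setminus\mathfrak m$ act invertibly on $\mathcal S^i(\pi_{\mathfrak m})$, so this is the decomposition of $\widetilde H^i$ into its localizations. The same argument applies to $H^d_c$, using Theorem 5.4(i). This proves (i), and (ii) follows because $\mathcal S^i$ depends only on $(G,\mu)$. ∎

In (ii) no compatibility with Hecke operators is required, and the two global groups may be unrelated. Thus the Galois action at $p$ on $\widetilde H^i_{\mathfrak m}$ is encoded in the action of $J(\mathbb Q_p)$ alone.

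Letting $m$ vary, we also get
$$\varprojlim_m\varinjlim_{U_p}H^i(X_{U_p},\mathbb Z/p^m)\cong\varprojlim_m\mathcal S^i(\Pi^\circ/p^m),\qquad \Pi^\circ=C^0(\Sigma,\mathbb Z_p).$$
So the same conclusions hold for $p$-adically completed cohomology.

**Example 6.2** (Inner forms of $\mathrm{GL}_n$). Let $F^+$ be a totally real field with $F^+\otimes\mathbb Q_p=K$. Let $F$ be its compositum with an imaginary quadratic field in which $p$ splits. Let $\mathbf G$ be the unitary similitude group of a division algebra of dimension $n^2$ over $F$, of signature $(a,n-a)$ at one real place, with $0<a<n$, and definite at the others. Then
$$G(\mathbb Q_p)=\mathbb Q_p^\times\times B^\times,\qquad J(\mathbb Q_p)=\mathbb Q_p^\times\times B'^\times,$$
where $B$ and $B'$ are central simple $K$-algebras whose invariants differ by $\pm a/n$. The flag variety is a Grassmannian, of dimension $d=a(n-a)$. By Lemma 2.2(ii), Corollary 6.1 applies as soon as $B'$ is not a division algebra.

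Suppose that $B'=M_n(K)$. As $a$ varies, $B^\times$ runs through all the non-split inner forms of $\mathrm{GL}_n(K)$. For $n\ge3$ we have $c\ge n\geq 3$, and therefore
$$\widetilde H^{d}_{\mathfrak m}\cong H^{d}_c(\Omega,\mathcal F_{\pi_{\mathfrak m}}).$$
The cases $a=1$ and $a=n-1$ are those of Scholze's functor. For the other values of $a$, the domain $\Omega$ is not proper.

**Example 6.3** (Unitary groups). Consider a compact PEL unitary Shimura variety in an odd number of variables, of any signature. Suppose that $p$ is odd and that no place of $F^+$ above $p$ splits in the CM field $F$. Every $p$-adic unitary group in an odd number of variables is quasi-split, so $c\ge2$ by Lemma 2.2(i). Hence the representation of the $p$-adic unitary similitude group on definite $p$-adic automorphic forms determines the completed cohomology of the Shimura variety in every degree, together with its Galois action at $p$.
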